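\documentclass[11pt,oneside]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\SL}{SL}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[A Kazhdan group quasi-isometric to an a-T-menable group]
{A Kazhdan group quasi-isometric to\\ an a-T-menable group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct an infinite finitely generated group with property~$T$ which is
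bi-Lipschitz equivalent to a group with the Haagerup property. The second
group acts properly on a CAT(0) cube complex.

The two groups belong to a family of small cancellation quotients of one free
product, whose presentations differ by a twisting of the relators.
\end{abstract}

\maketitle

\section{Introduction}

We show in this paper that a single quasi-isometry class of infinite finitely
generated groups can contain both a Kazhdan group and an a-T-menable one.
Recall that a countable group has property~$T$ if and only if each of its
isometric actions on a Hilbert space has a fixed point
\cite[Chapter~2]{BHV}. It is a-T-menable, or has the Haagerup property, if
one such action is proper. Throughout, ``proper'' means metrically proper.

An observation going back to Gersten shows that property~$T$ is not a
quasi-isometry invariant: a central extension of a Kazhdan group $Q$ by $\Z$
can be Kazhdan and quasi-isometric to $Q\times\Z$ \cite[Section~3.6]{BHV}.
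In \cite{Carette}, Carette used work of Whyte and of Cornulier and Valette to
prove that the Haagerup property is not invariant either. Fournier-Facio and
Genevois \cite{FFG} did the same for proper actions on CAT(0) cube complexes.

These results leave open whether a quasi-isometry can lead all the way from
one property to the other. The group $Q\times\Z$ contains an infinite Kazhdan
group, both of Carette's groups act on trees without fixed points, and the
groups in \cite{FFG} have infinite cubulated quotients. Among locally compact
groups there are easy examples, such as $\SL_3(\R)$ and its upper triangular
subgroup, but the latter is not unimodular. We settle the question for
discrete groups:

\begin{thm}\label{thm:main}
There is an infinite finitely generated group with property~$T$ which is
bi-Lipschitz equivalent to a finitely generated group with the Haagerup
property.
\end{thm}

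This is contained in the following statement, which is proved in
sections~\ref{sec:construction}--\ref{sec:T}. Cube complexes are allowed to
be infinite-dimensional.

\begin{thm}\label{thm:family}
Let $A$ be a finitely generated group, possibly trivial, acting properly on a
CAT(0) cube complex. There are finitely generated groups $G_c$, $c\in\Z$,
such that
\begin{enumerate}
\item any two of the $G_c$ are bi-Lipschitz equivalent,
\item $G_0$ has property~$T$,
\item for all large $c$, the group $G_c$ acts properly on a CAT(0) cube
complex and has the Haagerup property, and
\item each $G_c$ is infinite and contains $A$.
\end{enumerate}
\end{thm}

All the $G_c$ map onto one Kazhdan group $Q$. Each finitely supported
function $m:Q\to\Z$ gives a way of rewriting words, in which a letter is
modified according to its position in $Q$. We fix finitely many relators, and
present $G_c$ by all their rewritings with $\sum m=c$. For $c=0$ these include
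the original relators, which force property~$T$. For large $c$, certain
letters become long whatever $m$ is, and a metric small cancellation
condition results.

Several ingredients have a history. The walls of section~\ref{sec:sc} follow
Wise \cite{Wise}, whose construction was carried over to free products by
Martin and Steenbock \cite{MS}; see also \cite{JW}. Our proof of properness
adapts that of Arzhantseva and Osajda \cite{AO} for infinite $C'(\frac16)$
presentations. We need infinitely many relators and weighted syllables at
once, so we give a full proof. The relators have the shape used by Rips
\cite{Rips}. Ollivier and Wise \cite{OW} obtained a non-Hopfian Kazhdan group
by closing a presentation under a substitution while retaining small
cancellation, and we do this with substitutions that depend on position.
Relations expressing many elements as products of bounded length were used by
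Muranov \cite{Muranov}, and by Minasyan and Osin \cite{MO} to obtain fixed
point properties.

\section{Weighted small cancellation}\label{sec:sc}

\subsection{The condition $W(\lambda)$}
A \emph{wall structure} on a group $H$ consists of an $H$-set $\cW$ and a map
$b$ from $H$ to the finite subsets of $\cW$, with
$b(gh)=b(g)\mathbin{\triangle}g\,b(h)$. We require the length $|h|=\#b(h)$ to
be proper and to vanish only at the identity.

Taking copies of $\cW=H$, with $b(h)=\{1\}\mathbin\triangle\{h\}$, we can give
all nontrivial elements of a finite group the same prescribed positive even
length. If $H$ acts properly on a CAT(0) cube complex with base vertex $o$, we
get a wall structure from one such copy together with the hyperplanes
separating $o$ from $ho$. The word length on a free group and the
$\ell^1$-norm on a subgroup of $\Z^k$ also come from wall structures.

Let $P$ be the free product of finitely many groups $H_i$ with wall structures
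$(\cW_i,b_i)$. For $g\in P$, let $|g|$ be the sum of the lengths of the
syllables of $g$. This is a proper subadditive function. Let $\cT$ be the tree
whose vertices are the elements $g\in P$ and the cosets $gH_i$, with an edge
from $g$ to each $gH_i$. A geodesic which passes through $g$, $gH_i$, $gh$
\emph{reads} the syllable $h$ at the vertex $gH_i$. Segments of $\cT$ are
closed, have vertices as endpoints, and may be single vertices.

Let $\cR\subset P$ be a set of cyclically reduced elements, each with at least
two syllables. Let $N$ be its normal closure, and put $G=P/N$. An \emph{axis}
will mean the axis $\ell\subset\cT$ of a conjugate of some $r\in\cR$, and we
write $|\ell|=|r|$. The \emph{weight} of a segment $J\subset\ell$ is
\[
\wt_\ell(J)=\frac1{|\ell|}\sum_v|h_v|,
\]
where $v$ runs over the coset vertices of $J$, endpoints included, and $h_v$
is the syllable read by $\ell$ at $v$. A \emph{piece} of $\ell$ is a segment
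of $\ell$ which has at most one edge or lies on another axis.

\begin{defn}
The set $\cR$ satisfies $W(\lambda)$ if
\begin{enumerate}
\item each conjugate of an element of $\cR$ generates the stabilizer of its
axis, and
\item $\wt_\ell(J)\leq\lambda$ for every axis $\ell$ and every piece $J$ of
$\ell$.
\end{enumerate}
\end{defn}

Note that (1) makes $|\ell|$ well defined. For the rest of this section we
assume $W(\lambda)$ with $\lambda=1/200$. We first prove a form of
Greendlinger's lemma (compare \cite[Chapter~V]{LS}).

\begin{lem}\label{lem:greendlinger}
Let $1\neq h\in N$ and let $v$ be a vertex of $\cT$. Then $[v,hv]$ contains a
segment $J$ of some axis $\ell$ with $\wt_\ell(J)\geq1-5\lambda$. In
particular each $H_i$ embeds in $G$.
\end{lem}

\begin{proof}
Let $Y$ be a star with a $K(H_i,1)$ attached at its $i$-th tip, so that
$\widetilde Y$ is a tree of spaces over $\cT$. Write $h$ as a product of $d$
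conjugates of elements of $\cR^{\pm1}$, with $d$ minimal. This gives a map to
$Y$ from a disc with $d$ holes. The boundaries of the holes read relators, and
the outer boundary, starting from a base point $*$, lifts to a path which
crosses exactly the edges of $[v,hv]$, once each. Make the map transverse to
the midpoints of the edges of the star. Their preimage consists of disjoint
arcs and circles, and we consider only the arcs with at least one end on a
hole.

Geodesics of $\cT$ cross no edge twice, so no arc bounds a disc without holes
together with a boundary interval avoiding $*$. Call two arcs parallel if,
together with two such intervals, they bound a rectangle without holes. A
\emph{band} is a maximal family of parallel arcs.

Lifting to $\widetilde Y$ a band with both ends on holes, we find a segment
common to two axes, which the two lifted boundaries traverse in opposite
directions. These axes are distinct. Otherwise the two conjugates of relators
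would be mutually inverse, by (1). If the holes are different, this lets us
reduce $d$ by two. If they are the same, an element of $P$ reverses the axis,
contrary to (1). So each end of such a band covers a piece. Similarly, a band
from a hole to the outer boundary, which we call an \emph{outer} band, gives a
segment common to an axis and $[v,hv]$.

It now suffices to find a hole with at most six band ends, at most one of them
outer. Indeed, as $6\lambda<1$, one of them is then outer, and it has weight
at least $1-5\lambda$.

Suppose that some hole $O$ has two outer bands. Together with $O$, one arc
from each cuts off a region $\Delta$ which avoids $*$ and contains at least
one other hole. Choose $\Delta$ with the fewest holes. Then each hole inside
$\Delta$ has at most one outer band. If there is no such $O$, let $\Delta$ be
the whole disc and let $O$ be an auxiliary point next to $*$. Form a graph in
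the sphere whose vertices are $O$, the outer boundary, and the $d'$ holes
inside $\Delta$. It has one edge joining the first two vertices, and one edge
for each band meeting one of these $d'$ holes. No face is a monogon or a
bigon, so there are at most $3(d'+2)-6=3d'$ edges. Hence one of the $d'$ holes
has degree at most six.

For the last assertion, take $v=H_i$ and recall that a vertex is a piece.
\end{proof}

\subsection{Producing walls}

\begin{prop}\label{prop:walls}
If $\cR$ satisfies $W(1/200)$, then $G$ acts properly on a CAT(0) cube complex
and has the Haagerup property.
\end{prop}

\begin{proof}
Doubling each $\cW_i$, we may assume that all lengths are even. Let
$\cW=\bigsqcup_iP\times_{H_i}\cW_i$. Each element of $\cW$ is located at a
coset vertex. The \emph{crossings} at $gH_i$ of a geodesic passing through
$g$, $gH_i$, $gh$ are the $|h|$ elements of $g\,b_i(h)\subset\cW$.

Index the crossings of each axis $\ell$ by $\Z$, following the order of their
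vertices. By (1), the orderings can be chosen $P$-equivariantly, up to
reversal. Two crossings are \emph{opposite} on $\ell$ if their indices differ
by $|\ell|/2$. Let $\overline\cW$ be the quotient of $\cW$ by the equivalence
relation generated by opposition and by the action of $N$. It is a $G$-set.

For $g\in P$, let $b(g)\subset\overline\cW$ be the set of classes containing
an odd number of crossings of $[1,g]$. Then
$b(gg')=b(g)\mathbin\triangle g\,b(g')$, and $b(r)=\emptyset$ for $r\in\cR$.
So $b$ descends to $G$, and $G$ acts on the finite subsets of $\overline\cW$
by $Y\mapsto gY\mathbin\triangle b(g)$. These subsets are the vertices of a
CAT(0) cube complex, and the action extends to an affine isometric action on
$\ell^2(\overline\cW)$. To see that both actions are proper, we show that
$\#b(g)\geq|g|/2$ whenever $g$ has minimal length in $gN$.

Put $\gamma=[1,g]$. For every axis $\ell$ we have
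\begin{equation}\label{eq:half}
\wt_\ell(\gamma\cap\ell)\leq\tfrac12+2\lambda.
\end{equation}
Otherwise, after discarding end vertices which are cosets, we find a subword
of $g$ making up more than half the length of a relator, and $g$ can be
shortened.

\smallskip
\noindent\emph{Claim.} Let $w_0$ be a crossing of $\gamma$, at the vertex
$v_0$, which is equivalent to another crossing $w'$ of $\gamma$. Then $w_0$ is
a crossing of an axis $\ell$ such that $v_0$ is an endpoint of a subsegment of
$\gamma\cap\ell$ of weight at least $\frac12-8\lambda$.
\smallskip

There is a chain $w_0,w_1,\dots,w_k=hw'$ with $h\in N$, in which $w_{i-1}$ and
$w_i$ are opposite on an axis $\ell_i$. Take $k$ minimal. Let $v_i$ and $v'$
be the vertices of $w_i$ and $w'$. If $k=0$, then $h\neq1$ and
$[v',hv']\subset\gamma$, so Lemma~\ref{lem:greendlinger} contradicts
\eqref{eq:half}. Thus $k\geq1$. Also $\ell_i\neq\ell_{i+1}$, since otherwise
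$w_{i+1}\in Nw_{i-1}$ and the chain could be shortened. We prove the claim
with $\ell=\ell_1$.

The segment $[v_{i-1},v_i]\subset\ell_i$ has weight between $\frac12$ and
$\frac12+2\lambda$, and consecutive segments overlap in pieces. Cancelling
these overlaps gives a decomposition $[v_0,v_k]=\alpha_1\cdots\alpha_k$, where
$\alpha_i\subset[v_{i-1},v_i]$ is not a piece and $\alpha_1$ has weight at
least $\frac12-\lambda$. Write $[v_0,v']\cap[v_0,v_k]=[v_0,u]$. If $[v_0,u]$
contains all of $\alpha_1$ except possibly a terminal piece, the claim holds.
Otherwise
\[
[v',hv']=\beta_0\beta_1\cdots\beta_k,
\]
where $\beta_0=[v',u]\subset\gamma$, the segment $\beta_1$ is the part of
$\alpha_1$ after $u$, and $\beta_i=\alpha_i$ for $i\geq2$. None of
$\beta_1,\dots,\beta_k$ is a piece. In particular $h\neq1$, so $[v',hv']$
contains a segment $J$ of an axis $\ell'$ of weight at least $1-5\lambda$.

Each $J\cap\beta_i$ has weight at most $\frac12+2\lambda$ in $\ell'$, and for
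$i\geq1$ it is a piece unless $\ell'=\ell_i$. If $J$ contains $\beta_i$, with
$i\geq1$, then $\ell'=\ell_i$. So $J$ shares an edge with at most three of the
$\beta_i$. Its weight is therefore at most $\frac12+4\lambda$, unless
$\ell'=\ell_1$ and $J$ shares an edge with both $\beta_0$ and $\beta_1$. We
must be in this last case, and
\[
\wt_{\ell_1}(J\cap\beta_0)\geq(1-5\lambda)-(\tfrac12+2\lambda)-\lambda
=\tfrac12-8\lambda.
\]
The line $\ell_1$ contains $[v_0,u]$ as well as the edges at $u$ leading to
$v'$ and to $v_k$. Hence $u=v_0$, and the claim is proved.

Call an axis $\ell$ \emph{long} if
$\wt_\ell(\gamma\cap\ell)\geq\frac12-8\lambda$, and charge each $w_0$ as in
the claim to the long axis $\ell$ found there. By \eqref{eq:half}, the segment
from $v_0$ to one of the ends of $\gamma\cap\ell$ has weight at most
$11\lambda$. So at most $22\lambda|\ell|$ crossings are charged to $\ell$.

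If $\ell'$ is another long axis, then $\gamma\cap\ell'$ is not a piece, and so
it is not contained in $\gamma\cap\ell$. Thus deleting from $\gamma\cap\ell$
its endpoints and all vertices of other long axes removes just two pieces, one
at each end. The remaining vertices carry at least $(\frac12-10\lambda)|\ell|$
crossings of $\gamma$, and these sets of vertices are disjoint for distinct
$\ell$. As $22\lambda/(\frac12-10\lambda)<\frac12$, at least half of the
crossings of $\gamma$ are equivalent to no other.
\end{proof}

\section{The twisted construction}\label{sec:construction}

When a group acts by isometries on a Hilbert space and $p$ is a point, we
write $\delta_p(g)=\norm{gp-p}$. This function is subadditive and invariant
under inversion. Recall that for a Kazhdan group with a finite generating set
$S$, there is a constant $\kappa$ such that
\begin{equation}\label{eq:kazhdan}
\delta_p(g)\leq\kappa\max_{s\in S}\delta_p(s)
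\end{equation}
for all actions, all $p$ and all $g$. Indeed, there is a fixed point, and a
Kazhdan constant bounds the distance from $p$ to the fixed subspace.

The construction rests on the next proposition, whose proof is postponed to
section~\ref{sec:translates}.

\begin{prop}\label{prop:translates}
There are a free group $F$ with finite basis $\Sigma$, an element $t\in F$, a
group $Q$ and a constant $\kappa$ with the following property. For each
$n\geq1$ there are a surjective homomorphism $\pi:F\to Q$ and a subset
$U\subset Q$ such that, writing $fU$ for $\pi(f)U$:
\begin{enumerate}
\item Inequality \eqref{eq:kazhdan} holds for $Q$, the set $\pi(\Sigma)$ and
$\kappa$.
\item $tU=Q\setminus U$.
\item For all $\sigma_1,\dots,\sigma_n\in\Sigma$, the sets
$\sigma_1\cdots\sigma_iU$ with $1\leq i\leq n$ are pairwise disjoint, and the
union of any nonempty subfamily of them is a translate of $U$.
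\end{enumerate}
\end{prop}

Put $L=2000$. For $1\leq i\leq6$ and $1\leq l\leq L$, fix odd integers
$e_{il}$ whose absolute values are distinct and at least $3$, such that
$\sum_le_{il}=0$ for each $i$. For instance, use blocks of the form
$j,-(j+2),-(j+4),j+6$.

The remaining choices depend on two integers $n,n'\geq1$, which will be
specified in section~\ref{sec:T}. Take $\pi$ and $U$ as above. For
$\mathbf s=(\sigma_1,\dots,\sigma_n)\in\Sigma^n$ put
$U_{\mathbf s,i}=\sigma_1\cdots\sigma_iU$. For each nonempty
$I\subset\{1,\dots,n\}$ choose, independently of $n'$, an element
$f_{\mathbf s,I}\in F$ with
\begin{equation}\label{eq:union}
f_{\mathbf s,I}\,U=\bigsqcup_{i\in I}U_{\mathbf s,i}.
\end{equation}

\subsection{The free product}
In $\Z[\xi_1,\dots,\xi_n]$ put $\xi_I=\sum_{i\in I}\xi_i$. Let $E$ be the
additive group generated by the polynomials $\xi_I^{\,j}$, with
$I\neq\emptyset$ and $j=0,1,2$. It is invariant under integer translations of
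the variables, and it contains
\[
z=\xi_1^2+\dots+\xi_n^2.
\]
For each $\mathbf s\in\Sigma^n$ take a copy $E_{\mathbf s}$ of $E$, and let
$z_{\mathbf s}$ be its copy of $z$. Let $X$ be the additive group with basis
$\xi^0,\xi^1,\xi^2$, where $\xi$ is a further variable. Put $x_a=(\xi+a)^2\in X$
for $a\in\Z$, and $x=x_0$.

Let $K=\SL_3(\Z/\nu\Z)$ for a large prime $\nu$, and let $a_1,\dots,a_6$ be
its elementary generators. We work in the free product
\[
P=F*X*K*A*\mathop{\ast}_{\mathbf s\in\Sigma^n}E_{\mathbf s},
\]
which we write multiplicatively. Thus $x^2$ stands for the polynomial
$2\xi^2$. Extend $\pi$ to $P$ by killing all factors other than $F$. Put
\[
S=\{\sigma x,\ \sigma x^2:\sigma\in\Sigma\}.
\]
This set generates $F*\langle x\rangle$. For $g\in F*\langle x\rangle$, let
$\bar g\in F$ be obtained by deleting the letters $x$.

\subsection{The relators}
The relators of the \emph{first kind} are
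\begin{equation}\label{eq:first}
a_i^{-1}\,x\,t^{e_{i1}}\,x\,t^{e_{i2}}\cdots x\,t^{e_{iL}}\,x
\qquad(1\leq i\leq6).
\end{equation}
The relators of the \emph{second kind} have the form
\begin{equation}\label{eq:second}
h^{-1}\,k_1\,y\,k_2\,y\cdots y\,k_L\qquad(k_l\in K).
\end{equation}
There is one of them for each of the following finitely many pairs $(h,y)$:
\begin{enumerate}
\item[(a)] $y=x$, and $h$ is a nontrivial element of $F\cap\ker\pi$ of word
length at most $n'$, or one of finitely many nontrivial generators of $A$;
\item[(b)] $y=x$, and $h$ is one of $\xi^0,\xi^1\in X$;
\item[(c)] $y=f_{\mathbf s,I}\,x\,f_{\mathbf s,I}^{-1}$, and
$h=\xi_I^{\,j}\in E_{\mathbf s}$ with $j\in\{0,1,2\}$;
\item[(d)] $y=z_{\mathbf s}$ for $\mathbf s=(\sigma_1,\dots,\sigma_n)$, and
$h=g\bar g^{-1}$, where $g=\sigma_1x^{j_1}\cdots\sigma_kx^{j_k}$ with
$1\leq k\leq n$ and $j_i\in\{1,2\}$.
\end{enumerate}
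The elements $k_l$ are chosen afresh for each relator. We require that all of
them and their inverses be pairwise distinct, and distinct from the
$a_i^{\pm1}$. This is possible once $\nu$ is large.

Let $\cR$ be the finite set of relators of both kinds. Note that $\cR$ lies in
$\ker\pi$, and so do all the elements $h$ and $y$.

\subsection{Twisting}
Let $m:Q\to\Z$ be finitely supported. We view $m$ as a measure, so that
$(q^{-1}m)(V)=m(qV)$, and we call $m(Q)$ its \emph{mass}. Define an
automorphism $\alpha_m$ of each free factor of $P$ as follows. It is the
identity on $F$, $K$ and $A$. On $X$ it is the substitution
$\xi\mapsto\xi+m(U)$, and on $E_{\mathbf s}$ it is the substitution
$\xi_i\mapsto\xi_i+m(U_{\mathbf s,i})$.

For a product $w=h_1\cdots h_k$ of elements of the factors, put
$q_i=\pi(h_1\cdots h_{i-1})$ and
\[
w^{(m)}=\alpha_{q_1^{-1}m}(h_1)\cdots\alpha_{q_k^{-1}m}(h_k).
\]
On each factor either $\pi$ is trivial or all the $\alpha_m$ are the identity.
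So this formula is compatible with merging adjacent letters, and $w^{(m)}$
depends only on $w\in P$. We have
\begin{equation}\label{eq:rules}
\begin{gathered}
\pi(w^{(m)})=\pi(w),\qquad (w^{(m)})^{(m')}=w^{(m+m')},\\
(vw)^{(m)}=v^{(m)}\,w^{(\pi(v)^{-1}m)}.
\end{gathered}
\end{equation}

\begin{defn}
For $c\in\Z$, let $\cR_c=\{r^{(m)}:r\in\cR,\ m(Q)=c\}$. Let $N_c$ be the
normal closure of $\cR_c$ in $P$, and put $G_c=P/N_c$.
\end{defn}

\begin{prop}\label{prop:bilip}
If $m$ has mass $d$, then $w\mapsto w^{(m)}$ induces a bi-Lipschitz bijection
$G_c\to G_{c+d}$.
\end{prop}

\begin{proof}
By \eqref{eq:rules}, twisting by $m$ restricts to a homomorphism on $\ker\pi$.
Moreover, for $r\in\cR$ and $v\in P$,
\[
(v\,r^{(m')}v^{-1})^{(m)}=v^{(m)}\,r^{(m'+\pi(v)^{-1}m)}\,(v^{(m)})^{-1}.
\]
Hence $N_c$ is sent into $N_{c+d}$. Since $(hw)^{(m)}=h^{(m)}w^{(m)}$ for
$h\in N_c$, we obtain a map $G_c\to G_{c+d}$. Twisting by $-m$ gives its
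inverse.

Let $s$ be a generator of one of the factors. Then
$(ws)^{(m)}=w^{(m)}\alpha_{\pi(w)^{-1}m}(s)$. The last term takes only finitely
many values as $w$ varies, because $|m(V)|\leq\norm m_1$ for all $V\subset Q$.
So the map is Lipschitz, and so is its inverse.
\end{proof}

\section{The groups $G_c$ that are a-T-menable}\label{sec:haagerup}

\begin{prop}\label{prop:sc}
For any $n$ and $n'$, the factors of $P$ have wall structures for which
$\cR_c$ satisfies $W(1/200)$ for all large $c$.
\end{prop}

\begin{proof}
Use the word length on $F$, the $\ell^1$-norm of the coefficients on $X$ and
on each $E_{\mathbf s}$, and any wall structure on $A$. Give every nontrivial
element of $K$ the length $M$, an even number exceeding $n'$, $6n^2$ and the
lengths of the chosen generators of $A$. Note that $|x_a|=(1+|a|)^2$.

Twisting a relator \eqref{eq:second} replaces $h$ by $h^{(m)}$ and every $y$
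by $y^{(m)}$. We claim that, for each fixed relator,
\begin{equation}\label{eq:dominate}
y^{(m)}\text{ determines }h^{(m)},\qquad\text{and}\qquad
|h^{(m)}|\leq M+4|y^{(m)}|.
\end{equation}
In case (a) this holds because $h^{(m)}=h$. In case (c), put
$a=m(f_{\mathbf s,I}U)$. By \eqref{eq:union} we have
$h^{(m)}=(\xi_I+a)^j$, while
$y^{(m)}=f_{\mathbf s,I}\,x_a\,f_{\mathbf s,I}^{-1}$. So $y^{(m)}$ determines
$a$, and $|h^{(m)}|\leq(n+|a|)^2\leq2n^2+2|y^{(m)}|$. Case (b) is the same,
with $a=m(U)$. In case (d), put $m_i=m(U_{\mathbf s,i})$. Then
\[
y^{(m)}=\sum_{i=1}^n(\xi_i+m_i)^2,\qquad
h^{(m)}=\sigma_1x_{m_1}^{j_1}\cdots\sigma_kx_{m_k}^{j_k}\,\bar g^{-1}.
\]
The linear terms of $y^{(m)}$ determine the $m_i$, and its constant term is
$\sum m_i^2$. As $|h^{(m)}|\leq6n+4\sum m_i^2$, this proves
\eqref{eq:dominate}.

Twisting a relator \eqref{eq:first} by a measure $m$ of mass $c$ replaces the
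letters $x$ alternately by $x_a$ and $x_{c-a}$, where $a=m(U)$. This is because
odd powers of $t$ exchange $U$ and its complement.

Call the following subwords of elements of $\cR_c$ \emph{keys}: the subwords
$k_l\,y^{(m)}k_{l+1}$ in the second kind, and the syllables $t^{e_{il}}$
together with their two neighbours in the first kind. Each key occurs exactly
once in the cyclic words $r^{\pm1}$, $r\in\cR_c$. Indeed, $k_l$ identifies the
untwisted relator, the position and the orientation, and then $y^{(m)}$
identifies the twisted relator by \eqref{eq:dominate}. In a relator of the
second kind, an $F$-syllable lying between two $X$-syllables belongs to
$\Sigma^{\pm1}$, so it is not one of the proper powers $t^{\pm e_{il}}$. Thus a
key of the first kind occurs only in relators of the first kind. There
$t^{e_{il}}$ identifies $i$, the position and the orientation, and its
neighbours identify $a$.

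Consequently a segment which reads a key lies on only one axis. Since $P$ acts
freely on the vertices $g\in P$ of $\cT$, condition (1) of $W(\lambda)$ also
follows. It remains to bound the weight of a piece $J$. We know that no
subsegment of $J$ reads a key.

Suppose the axis is of the second kind. If $J$ contained five $K$-vertices, it
would read the middle three syllables completely, and hence would read a key.
So $J$ meets at most four $K$-vertices and five of the gaps between such
vertices. By \eqref{eq:dominate}, its weight is at most
\[
\frac{4M+5|y^{(m)}|+|h^{(m)}|}{LM+(L-1)|y^{(m)}|}\leq\frac9{L-1}<\frac1{200}.
\]

Suppose the axis is of the first kind. Then $J$ contains at most two
$F$-vertices, and so at most four $X$-vertices and one $K$-vertex. Put
$B=\max(|x_a|,|x_{c-a}|)$. Whatever $a$ is, $B\geq c^2/4$. Take $c$ so large
that $c^2/4\geq M+2\max|t^{e_{il}}|$. The relator has length at least $LB/2$,
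so the weight of $J$ is at most $5B/(LB/2)=1/200$.
\end{proof}

\section{The group $G_0$ is Kazhdan}\label{sec:T}

\subsection{Three estimates for displacements}
All actions here are isometric actions on Hilbert spaces. A nonempty bounded
set $O$ has a unique circumcenter $o$. If $r$ is its circumradius and $O$ lies
in the ball of radius $r'$ about $o'$, then
\begin{equation}\label{eq:center}
\norm{o-o'}^2\leq r'^2-r^2.
\end{equation}
The first two lemmas are variations on familiar circumcenter and limit
arguments (compare \cite[Chapters~2 and~3]{BHV}).

\begin{lem}\label{lem:fixed}
Let $S$ be a finite set of isometries, and put
$D(p)=\max_{s\in S}\delta_p(s)$. Let $C\geq1$ and $n\geq16C^2$. Suppose that
$\delta_p(g)\leq CD(p)$ for every $p$ and every product $g$ of at most $n$
elements of $S$. Then $S$ has a common fixed point.
\end{lem}

\begin{proof}
Let $O_j$ be the set of images of $p$ under products of at most $j$ elements
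of $S$, the empty product included. Let $o_j$ and $r_j$ be its circumcenter
and circumradius. We have $0=r_0\leq\dots\leq r_n\leq CD(p)$, so
$r_{j+1}^2-r_j^2\leq D(p)^2/16$ for some $j<n$. For $s\in S$, both $O_j$ and
$sO_j$ lie in $O_{j+1}$. By \eqref{eq:center}, both $o_j$ and $so_j$ are within
$D(p)/4$ of $o_{j+1}$. Thus $D(o_j)\leq D(p)/2$, while
$\norm{o_j-p}\leq CD(p)$. Iterating gives a Cauchy sequence, whose limit is
fixed.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $\pi:F\to Q$ and $\kappa$ be as in Proposition~\ref{prop:translates}, and
let $\Phi\subset F$ be finite. There is an integer $n'$ such that the following
holds for every action of $F$, every $p$ and every $D\geq 0$. If
$\delta_p\leq D$ on $\Sigma$ and on the elements of $\ker\pi$ of length at most
$n'$, then $\delta_p\leq(3\kappa+3)D$ on $\Phi$.
\end{lem}

\begin{proof}
Otherwise take a counterexample for each $n'$, rescale so that $D=1$, and pass
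to an ultralimit of the pointed Hilbert spaces. We obtain an action with
$\delta_p\leq1$ on $\Sigma\cup\ker\pi$, and $\delta_p(f)\geq3\kappa+3$ for some
$f\in\Phi$. The circumcenter $o$ of the orbit of $p$ under $\ker\pi$ is within
distance $1$ of $p$. It lies in the affine subspace fixed by $\ker\pi$, on which
$Q$ acts. As $\delta_o\leq3$ on $\Sigma$, we get $\delta_o(f)\leq3\kappa$. So
$\delta_p(f)\leq3\kappa+2$, a contradiction.
\end{proof}

The element $z\in E$ is a sum of $n$ squares. The next lemma shows that its
displacement is nevertheless controlled independently of $n$.

\begin{lem}\label{lem:squares}
There is an absolute constant $C_0$ such that, for every $n$, every action of
$E$ and every point $p$,
\[
\delta_p(z)\leq C_0\max_I\delta_p(\xi_I^2).
\]
\end{lem}

\begin{proof}
Let $\epsilon$ be uniformly distributed in $\{\pm1\}^n$. Let $v$ and $w$ be
independent random vectors whose coordinates are independent, and equal to
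$-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Consider the random
polynomials
\[
u_1=(\epsilon\cdot\xi)^2,\qquad u_2=2(v\cdot\xi)(w\cdot\xi).
\]
The identities
\begin{align*}
(\xi_I-\xi_{I^c})^2&=2\xi_I^2+2\xi_{I^c}^2-\xi_{\{1,\dots,n\}}^2,\\
2\xi_I\xi_J&=\xi_{I\cup J}^2+\xi_{I\cap J}^2-\xi_{I\setminus J}^2
-\xi_{J\setminus I}^2
\end{align*}
show that $u_1$ and $u_2$ are signed sums of at most $16$ squares $\xi_I^2$.
So it suffices to prove that
\begin{equation}\label{eq:average}
\psi(z)\leq C\,\bigl(\EE\psi(u_1)+\EE\psi(u_2)\bigr)
\end{equation}
for $\psi=\delta_p^2$, with an absolute constant $C$.

For $\theta\in\R/\Z$, let $\norm\theta$ be its distance to $0$. Then
$8\norm\theta^2\leq1-\cos2\pi\theta\leq2\pi^2\norm\theta^2$. For $\tau>0$ the
function $e^{-\tau\psi}$ is positive definite, by Schoenberg's theorem. By
Bochner's theorem, $(1-e^{-\tau\psi})/\tau$ is the integral of the functions
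$1-\cos2\pi\chi$ against a positive measure on the homomorphisms
$\chi:E\to\R/\Z$. Letting $\tau\to0$, we see that it suffices to prove
\eqref{eq:average} for $\psi=\norm{\chi(\cdot)}^2$.

Let $b_{ij}\in[-\frac12,\frac12]$ represent $\chi(2\xi_i\xi_j)$, and put
$B=\min(1,\sum_{i,j}b_{ij}^2)$. Modulo $1$ we have
$\chi(z)=\chi(u_1)-\sum_{i<j}\epsilon_i\epsilon_jb_{ij}$. The variables
$\epsilon_i\epsilon_j$ are orthonormal, so
\[
\norm{\chi(z)}^2\leq2\,\EE\norm{\chi(u_1)}^2+2B.
\]
It remains to bound $B$ by a multiple of $\EE\norm{\chi(u_2)}^2$.

For any $\theta_1,\dots,\theta_n\in\R/\Z$ we have
\[
\EE\cos\Bigl(2\pi\sum w_j\theta_j\Bigr)=\prod\cos^2\pi\theta_j
\leq\exp\Bigl(-4\sum\norm{\theta_j}^2\Bigr).
\]
Hence, with $\rho=1/40$,
\begin{equation}\label{eq:khintchine}
\EE\Bigl\|\sum w_j\theta_j\Bigr\|^2\geq
\rho\min\Bigl(1,\sum\norm{\theta_j}^2\Bigr).
\end{equation}
Put
\[
\beta_i=\sum_jw_jb_{ij},\qquad Y=\sum_i\norm{\beta_i}^2,\qquad
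s_i=\min\Bigl(1,\sum_jb_{ij}^2\Bigr),\qquad s=\sum_is_i,
\]
so that $\min(1,s)=B$. By \eqref{eq:khintchine}, $\EE Y\geq\rho s$. Since
$\EE\beta_i^4\leq3(\sum_jb_{ij}^2)^2$ and $\norm{\beta_i}\leq1$, we have
$\EE\norm{\beta_i}^4\leq3s_i^2$. Minkowski's inequality then gives
$\EE Y^2\leq3s^2$. For $0<\eta\leq1$ we have
$\min(1,Y)\geq\eta Y-\eta^2Y^2$. Taking $\eta=\rho/(6\max(1,s))$ yields
\[
\EE\min(1,Y)\geq\eta s(\rho-3\eta s)\geq\rho^2B/12.
\]
Finally $\chi(u_2)=\sum v_i\beta_i$ modulo $1$. Applying
\eqref{eq:khintchine} to $v$, with $w$ fixed, we get
$\EE\norm{\chi(u_2)}^2\geq\rho^3B/12$.
\end{proof}

\subsection{Choice of the parameters}

\begin{prop}\label{prop:T}
For suitable $n$ and $n'$, the group $G_0$ has property~$T$.
\end{prop}

\begin{proof}
Given $n$, let $\Phi\subset F$ consist of the elements $f_{\mathbf s,I}$ and
the products of at most $n$ elements of $\Sigma$. Take $n'$ from
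Lemma~\ref{lem:kernel}.

The zero measure has mass zero, so the untwisted relators $\cR$ hold in $G_0$.
The image of $S$ generates $G_0$: the subgroup it generates contains $F$ and
$x$, then $K$ by \eqref{eq:first}, and then $A$, $X$ and the $E_{\mathbf s}$ by
(a), (b) and (c).

Consider an action of $G_0$ and a point $p$, and put
$D=\max_{s\in S}\delta_p(s)$. Say that a family of elements is
\emph{controlled} if $\delta_p\leq CD$ on it, for a constant $C$ independent of
the action, of $p$, and of $n$, $n'$ and $\nu$.

The elements of $\Sigma\cup\{x\}$ are controlled. Since $t$ and the $e_{il}$
were fixed before $n$, the relators \eqref{eq:first} show that the $a_i$ are
controlled. By \eqref{eq:kazhdan} for $\SL_3(\Z)$, the whole of $K$ is
controlled. Each relator \eqref{eq:second} gives
\[
\delta_p(h)\leq L\Bigl(\delta_p(y)+\max_{k\in K}\delta_p(k)\Bigr),
\]
so $h$ is controlled whenever $y$ is.

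By (a), the elements of $F\cap\ker\pi$ of length at most $n'$ are controlled.
By Lemma~\ref{lem:kernel}, so is $\Phi$; here we use that $\kappa$ does not
depend on $n$. By (c), all the squares $\xi_I^2\in E_{\mathbf s}$ are
controlled. By Lemma~\ref{lem:squares}, so are the $z_{\mathbf s}$. Finally, let
$g$ be a product of at most $n$ elements of $S$. By (d) the elements
$g\bar g^{-1}$ are controlled, and $\bar g\in\Phi$, so the elements $g$ are
controlled.

We have found a constant $C\geq1$, independent of $n$, such that
$\delta_p(g)\leq CD$ for all these $g$. Choose $n\geq16C^2$. By
Lemma~\ref{lem:fixed}, every action of $G_0$ has a fixed point.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:family}]
Take $n$ and $n'$ as in Proposition~\ref{prop:T}, which gives (2). Assertion
(1) is Proposition~\ref{prop:bilip}, and (3) follows from
Propositions~\ref{prop:sc} and~\ref{prop:walls}. For large $c$, the factors $F$
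and $A$ embed in $G_c$ by Lemma~\ref{lem:greendlinger}. Twisting fixes these
factors pointwise, so by Proposition~\ref{prop:bilip} they embed in every
$G_c$. This gives (4).
\end{proof}

\section{A subset of a Kazhdan group with many translates}
\label{sec:translates}

We now prove Proposition~\ref{prop:translates}. The required identities
between sets are easy to arrange in a Cantor set, and we transfer them to a
Kazhdan group by means of an almost equivariant map.

Let $Q$ be a torsion-free non-elementary hyperbolic group with property~$T$,
for instance a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$
\cite[Section~3.3]{BHV}. We use the following standard facts \cite{Gromov}. The
boundary $\partial Q$ has no isolated points, and $Q$ acts minimally on it.
Each nontrivial element has exactly two fixed points and acts with north-south
dynamics. The pairs of attracting and repelling points are dense in
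$\partial Q\times\partial Q$. The next lemma is a version of the paradoxical
towers of \cite{GGKN}.

\begin{lem}\label{lem:pingpong}
Let $B\subset Q$ be finite and contain $1$, and let $k\geq1$. There are
elements $\tau_j\in Q$ and nonempty sets $O_j\subset Q$, for
$j\in\{\pm1,\dots,\pm k\}$, such that the sets $bO_j$, indexed by $b\in B$ and
$j$, are pairwise disjoint, and
\[
\tau_{-j}=\tau_j^{-1},\qquad\tau_j(Q\setminus O_{-j})=O_j.
\]
\end{lem}

\begin{proof}
Choose points $\eta_j\in\partial Q$ such that the $b\eta_j$ are all distinct,
and then open neighbourhoods $V_j$ of them such that the $bV_j$ are pairwise
disjoint. For $j>0$ choose $\tau_j$ with
$\tau_j(\partial Q\setminus V_{-j})\subset V_j$. Fix $\eta\in\partial Q$, and
for $j>0$ put $O_{-j}=\{q:q\eta\in V_{-j}\}$ and
$O_j=\tau_j(Q\setminus O_{-j})$. These sets are nonempty by minimality, and
$O_j\eta\subset V_j$ for all $j$. The lemma follows.
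\end{proof}

Let $\cC$ be the one-point compactification of $Q\times\{0,1\}^{\mathbb N}$,
with a compatible metric $d$. It is a Cantor set. The group $Q$ acts on $\cC$
through the first coordinate, fixing $\infty$, and for each $y\in\cC$ we have
$qy\to\infty$ as $q$ leaves finite sets. Identifying $\cC$ with the standard
Cantor set, we also let Thompson's group $V$ act on it. This group is finitely
generated \cite{CFP}. It is transitive on the nonempty proper clopen subsets,
since any two nonempty clopen sets can be cut into the same number of
cylinders. Let $F_0$ be a free group with basis $t_1,\dots,t_k$, $k\geq2$,
mapping onto $V$. Then $H=Q*F_0$ acts on $\cC$.

\begin{lem}\label{lem:almost}
For each finite $\Phi\subset H$ and each $\epsilon>0$, there are a
homomorphism $\varphi:H\to Q$ which is the identity on $Q$, and a map
$\zeta:Q\to\cC$, such that
\[
d\bigl(\zeta(\varphi(f)\omega),\,f\zeta(\omega)\bigr)<\epsilon
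\qquad\text{for all }f\in\Phi,\ \omega\in Q.
\]
\end{lem}

\begin{proof}
Put $t_{-j}=t_j^{-1}$, and let $S_0$ be a finite symmetric generating set of
$Q$ containing $1$. By uniform continuity we may assume that $\Phi$ consists of
$S_0$ and the $t_j$.

Choose a finite set $Y\subset\cC$ and a map $y\mapsto[y]$ from $\cC$ to $Y$
such that $d(f[y],fy)<\epsilon$ for all $y\in\cC$ and $f\in\Phi$. Choose a
finite set $B\subset Q$ containing $1$ such that
\begin{equation}\label{eq:far}
d(sqy,\infty)<\epsilon/2\qquad\text{for }s\in S_0,\ q\in Q\setminus B,\ y\in Y.
\end{equation}
Apply Lemma~\ref{lem:pingpong}. Put $\varphi(t_j)=\tau_j$ and
$O=\bigcup O_j$. Given points $y_\omega\in Y$ for $\omega\in O$, define
\[
\zeta(b\omega)=by_\omega\quad(b\in B,\ \omega\in O),\qquad
\zeta=\infty\ \text{ outside }BO.
\]
We claim that the $y_\omega$ can be chosen so that
\begin{equation}\label{eq:system}
y_\omega=[\,t_j\,\zeta(\tau_j^{-1}\omega)\,]\qquad
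\text{for all $j$ and all }\omega\in O_j.
\end{equation}

The equation for $\omega\in O_j$ prescribes $y_\omega$ either as a constant or
as a function of a single unknown $y_{\omega'}$. In the second case
$\omega=\tau_jb\omega'$, with $b\in B$, $\omega'\in O_{j'}$ and
$b\omega'\notin O_{-j}$. Then $bO_{j'}$ is a proper subset of
$Q\setminus O_{-j}$, so $\tau_jb$ maps $O_{j'}$ onto a proper subset of $O_j$.
A cycle of dependencies would therefore give an element of $Q$ which fixes a
point of $Q$ and maps some $O_j$ onto a proper subset of itself. This is
impossible. So every finite subsystem of \eqref{eq:system} can be solved
recursively, and the claim follows from the compactness of $Y^O$.

We check the required inequality. Let $\omega\in Q$. For each $j$, either
$\tau_j\omega\in O_j$ or $\omega\in O_{-j}$. Accordingly, either
$\zeta(\tau_j\omega)=[t_j\zeta(\omega)]$ or
$\zeta(\omega)=[t_j^{-1}\zeta(\tau_j\omega)]$. In both cases the inequality
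holds for $f=t_j$.

Now let $s\in S_0$. If $\omega=b\omega_0$ with $\omega_0\in O$ and $b,sb\in B$,
then $\zeta(s\omega)=s\zeta(\omega)$. Suppose this is not the case. Then
$s\zeta(\omega)$ is either $\infty$ or of the form $(sb)y$ with $sb\notin B$ and
$y\in Y$. Likewise $\zeta(s\omega)$ is either $\infty$ or of the form
$s(s^{-1}b')y'$ with $s^{-1}b'\notin B$ and $y'\in Y$. By \eqref{eq:far}, both
points are at distance less than $\epsilon/2$ from $\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:translates}]
Let $g_0=1,g_1,\dots,g_r$ generate $H$. Choose a nonempty clopen set
$W\subset\cC$ so small that $W'=\bigcup g_iW$ is a proper subset of $\cC$.
Split $W$ into two nonempty clopen sets $U_0$ and $W_0$, and choose $g\in F_0$
with $gW'=W_0$. The elements $gg_i$ generate $H$, and each maps $W$ into $W_0$.
Let $F$ be free on a set $\Sigma$ of symbols for these elements, so that $F$
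maps onto $H$ and acts on $\cC$. Choose $t\in F$ with $tU_0=\cC\setminus U_0$.
None of these choices involves $n$.

Every nonempty positive word in $\Sigma$ maps $U_0$ into $W_0$. Hence for
$\sigma_1,\dots,\sigma_n\in\Sigma$ the sets $\sigma_1\cdots\sigma_iU_0$ are
pairwise disjoint subsets of $W_0$. The union of a nonempty subfamily is a
nonempty proper clopen set, so it equals $fU_0$ for some $f\in F$. Thus (2) and
(3) hold for $U_0\subset\cC$. For a given $n$, they amount to finitely many
Boolean identities among sets $fU_0$, with $f$ in a finite set
$\Psi\subset F$.

Apply Lemma~\ref{lem:almost} to the image of $\Psi^{-1}$ in $H$, with
$\epsilon=d(U_0,\cC\setminus U_0)$. Let $\pi$ be the composition of $F\to H$
with $\varphi$, and put $U=\zeta^{-1}(U_0)$. For $f\in\Psi$ and $\omega\in Q$,
the points $\zeta(\pi(f)^{-1}\omega)$ and $f^{-1}\zeta(\omega)$ are either both
in $U_0$ or both outside it. This says that
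\[
\pi(f)U=\zeta^{-1}(fU_0).
\]
Boolean identities are preserved by taking preimages, so (2) and (3) hold for
$U$.

Finally, write each element of $S_0\subset H$ as a word in $\Sigma^{\pm1}$, once
and for all. Since $\varphi$ is the identity on $Q$, these words are sent by
$\pi$ to the elements of $S_0$, whatever $n$ is. So $\pi$ is surjective, and
\eqref{eq:kazhdan} for $Q$ and $S_0$ gives (1) with a constant independent of
$n$.
\end{proof}

\section{Problems}

Our presentations are infinite, and our groups have torsion. Can the two groups
in Theorem~\ref{thm:main} be finitely presented? Can they be torsion-free?

Can an infinite Kazhdan group be quasi-isometric to a group acting properly on
a finite-dimensional CAT(0) cube complex?

Can an infinite a-T-menable group be quasi-isometric to a group which has the
fixed point property on $L^p$-spaces for every $p\in(1,\infty)$?

\end{document}
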